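\documentclass[12pt,reqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\ve}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\nrd}{nrd}

\begin{document}

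\title{Sieving polynomial values on ternary quadrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Under mild non-degeneracy conditions, we show that the values of a polynomial
on an arithmetic orbit in a ternary affine quadric have level of distribution
$1/3$. The usual spectral argument stops at $1/4$, even if Selberg's eigenvalue
conjecture is assumed. For the sequence $r(n-2)r(n+2)$ behind the hyperbolic
prime number theorem, this doubles the known level and lowers the number of
prime factors from seven to four. We also prove an analogue of Chen's theorem
for triples of sums of two squares, with a lower bound of the conjectured order.
\end{abstract}

\subjclass[2020]{11N36 (11D09, 11E25, 11F72)}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{s:intro}

A polynomial is expected to take prime values on the integral points of a
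homogeneous variety unless there is a good reason why it cannot. The affine
sieve of Bourgain, Gamburd and Sarnak \cite{bgs} and of Nevo and Sarnak
\cite{ns} produces values with a bounded number of prime factors. The bound is
governed by the {\em level of distribution}, which is the size of the moduli
$q$ for which one can count the values divisible by $q$. This paper concerns
quadrics in three variables, where the level also controls progress on two
classical questions about sums of two squares.

Let $Q\in\ZZ[X_1,X_2,X_3]$ be a non-singular indefinite quadratic form, and let
$m$ be an integer such that $-m\det(Q)$ is not a square in $\QQ$. Let $Y$ be
the surface
$$
Q(X_1,X_2,X_3)=m,
$$
and suppose that we are given $\y\in Y(\ZZ)$. We identify $\QQ^3$ with the
elements of trace zero in an indefinite quaternion algebra $A$ over $\QQ$, in
such a way that $Q$ is proportional to the reduced norm. The elements of norm
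one act on $Y$ by $\gamma\cdot\bv=\gamma\bv\gamma^{-1}$.

Fix an order $\cO\subset A$. Let $\Gamma$ be a congruence subgroup of the group
$\cO^1$ of norm one units, which contains $-1$ and preserves $\ZZ^3$, and put
$$
\Gamma(\ell)=\{\gamma\in\Gamma:\gamma\equiv\pm1\bmod \ell\cO\}.
$$
If $\Xi\subset\Gamma$ is a union of cosets of a subgroup of finite index, we
write $\delta(\Xi)$ for the proportion of cosets that it contains. On fixing an
isomorphism $A\otimes\RR\simeq \mathrm{M}_2(\RR)$, we may view $\Gamma$ as a
lattice in $\SL_2(\RR)$, acting on the upper half-plane $\HH$. Let
$\|\gamma\|^2$ be the sum of the squares of the entries of $\gamma$. Then
$\gamma\cdot\y$ has coordinates $O(\|\gamma\|^2)$, and the number of
$\gamma\in\Gamma$ with $\|\gamma\|^2\leq x$ is asymptotic to $c_\Gamma x$, where
$c_\Gamma=2\pi/\mathrm{vol}(\Gamma\backslash\HH)$.

Given $f\in\ZZ[X_1,X_2,X_3]$, we put $C=Y\cap\{f=0\}$ and
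$$
g(q)=\frac{\#C(\ZZ/q\ZZ)}{\#Y(\ZZ/q\ZZ)}.
$$
Implied constants may depend on $Y,\y,\Gamma$ and $f$, and on $\ve>0$, whose
value may change from line to line. Everything in the paper rests on the
following estimate.

\begin{theorem}\label{t:level}
Assume that $C$ contains no line over $\overline\QQ$. Then there exists
$M\in\NN$ with the following property. Let $\ell\in\NN$, let $\Xi$ be a union
of cosets of $\Gamma(\ell)$ in $\Gamma$, and let $q\leq x^{1/3}$ be square-free
and coprime to $\ell M$. Then
$$
\#\{\gamma\in\Xi:\|\gamma\|^2\leq x,~q\mid f(\gamma\cdot\y)\}
=c_\Gamma\delta(\Xi)g(q)x+O(\ell^2q^{-3/4}x^{11/12+\ve}).
$$
\end{theorem}

For fixed $\ell$, the error terms with $q\leq D$ sum to
$O(D^{1/4}x^{11/12+\ve})$. Thus the level of distribution is $1/3$.

The usual approach splits the condition $q\mid f$ into about $q$ residue
classes. With a smooth weight, each class is counted with an error
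$O(x^{1/2+\theta+\ve})$, where $\theta$ is an admissible exponent towards
Selberg's eigenvalue conjecture. This gives the level $1/4-\theta/2$ of Liu and
Sarnak \cite{ls}. It equals $25/128$ for the Kim--Sarnak value $\theta=7/64$,
and would be $1/4$ if the conjecture were known.

\begin{rem}
For homogeneous $f$, Hong and Kontorovich \cite{hk} state the level
$1/2-\theta$, including in the setting of \cite{ls}. They replace the
stabiliser of $\y$ by that of the line spanned by $\y$. On the cone $m=0$ this
lowers the index by a factor of about $q$. When $p\nmid m$, however, a line
through the origin modulo $p$ meets $Y$ in at most two points, and we have not
been able to recover the gain for $m\neq0$. We make no use of their result, and
we do not require $f$ to be homogeneous.
\end{rem}

Our first application is a bound for the number of prime factors which depends
only on the degree of $f$. Let $\omega(n)$ count the distinct primes dividing
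$n$.

\begin{theorem}\label{t:almost}
Let $f$ have degree $d$. Assume that $C$ is irreducible over $\QQ$ and contains
no line over $\overline\QQ$. Assume also that for every $N\in\NN$ there exists
$\gamma\in\Gamma$ such that $f(\gamma\cdot\y)$ is coprime to $N$. Then, for
large $x$,
$$
\#\{\gamma\in\Gamma:\|\gamma\|^2\leq x,~\omega(f(\gamma\cdot\y))\leq 3d+1\}
\gg\frac{x}{\log x}.
$$
Moreover, the points $\bv\in\Gamma\cdot\y$ with $\omega(f(\bv))\leq 3d+1$ are
Zariski dense in $Y$.
\end{theorem}

A well-known special case is the hyperbolic prime number theorem of Friedlander
and Iwaniec \cite{fi}. It asserts that the number of $\gamma\in\SL_2(\ZZ)$ for
which $\|\gamma\|^2$ is a prime up to $x$ has order $x/\log x$. Their lower
bound is conditional on a hypothesis close to the Elliott--Halberstam
conjecture. For odd $n$ there are $\frac12r(n-2)r(n+2)$ matrices with
$\|\gamma\|^2=n$, where $r$ counts representations as a sum of two squares.
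The work of Friedlander and Iwaniec gives the level $1/12$ for this sequence.
Sedunova \cite{sed} has recently raised it to $1/6$, obtaining values with at
most seven prime factors, and has formulated the level $\vartheta$ as a
hypothesis $R(\vartheta)$. (Shparlinski and Xiao \cite{sx} treat the same
problem with the matrices ordered by their largest entry.) The next result
establishes $R(1/3)$. We write $\chi$ for the non-principal character modulo
$4$.

\begin{theorem}\label{t:hyp}
For odd square-free $q\leq x^{1/3}$ we have
\begin{equation}\label{eq:hyp}
\sum_{\substack{n\leq x,~q\mid n\\ n\equiv3\bmod 4}}r(n-2)r(n+2)
=\frac{8x}{q}\prod_{p\mid q}\frac{p-\chi(p)}{p+\chi(p)}
+O(q^{-3/4}x^{11/12+\ve}).
\end{equation}
Furthermore, for large $x$, there are $\gg x/\log x$ matrices
$\gamma\in\SL_2(\ZZ)$ such that $\|\gamma\|^2\leq x$ is square-free and has at
most four prime factors.
\end{theorem}

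Our final result concerns the set $\cB$ of positive integers that are sums of
two squares. Answering a question of Littlewood, Hooley \cite{h2} proved that
for any distinct integers $h_1,h_2,h_3$ there are infinitely many $n$ with
$n+h_1,n+h_2,n+h_3\in\cB$. The $k$-tuple conjecture of Freiberg, Kurlberg and
Rosenzweig \cite{fkr} predicts that the number of such $n\leq x$ has order
$x/(\log x)^{3/2}$. The upper bound is known \cite{nowak}, and for pairs
$n,n+1$ the expected lower bound is due to Hooley \cite{h3} and Indlekofer
\cite{ind}. For triples, Freiberg \cite{fr} proves the lower bound
$x^{1/2-\ve}$. He also reports a stronger bound, obtained by spectral methods in
a preprint of Iyer and Claude, but no bound of the expected order is known. We
reach this order at the cost of two exceptional primes in one of the three
numbers.

\begin{theorem}\label{t:triple}
Let $h_1,h_2,h_3$ be distinct integers and let $\Delta>0$. For large $x$, there
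are
$$
\gg_{h_1,h_2,h_3,\Delta}\frac{x}{(\log x)^{3/2}}
$$
positive integers $n\leq x$ such that $n+h_1,n+h_2\in\cB$, and either
$n+h_3\in\cB$ or $n+h_3=p_1p_2b$, with $b\in\cB$ and primes
$p_1,p_2>x^{1/3-\Delta}$.
\end{theorem}

The hyperbolic prime number theorem and the conjecture on triples both remain
open, and we cannot exclude the second alternative in Theorem \ref{t:triple}.
On the other hand, our deductions of Theorems \ref{t:hyp} and \ref{t:triple}
each need a level strictly greater than $1/4$. The usual approach would
therefore not suffice for them, even under Selberg's conjecture.

The proof of Theorem \ref{t:level} occupies \S\ref{s:count}. We do not split
into residue classes. The classes on which $q\mid f$ form a set of about $q$
points on a hyperbolic surface of area about $q^2$, and we apply the
Cauchy--Schwarz inequality to this set as a whole. This device comes from the
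work of Grimmelt and Merikoski \cite{gm} on automorphic kernels, and the idea of
controlling exceptional eigenvalues by counting lattice points goes back to
Sarnak and Xue \cite{sxue}. What has to be shown is that our points are well
spaced. The reason is geometric: the group elements $\sigma$ for which $C$ and
$\sigma\cdot C$ share a component lie on a subvariety of codimension at least
two. The applications are then deduced by sieve methods in \S\ref{s:weighted}
and \S\ref{s:triple}.

\section{Counting on ternary quadrics with congruences}\label{s:count}

\subsection{The main estimate}

Let $\Lambda\subset\Gamma$ be a congruence subgroup containing $-1$, and let
$\cS\subset\Gamma$ satisfy $\Lambda\cS=\cS$. For $R\geq1$, we measure the
spacing of $\cS$ by
$$
E(\cS;R)=\sum_{\gamma\in\Lambda\backslash\cS}~
\sum_{\substack{\sigma\in\Gamma,~\gamma\sigma\in\cS\\ \|\sigma\|\leq30R}}
\frac1{\|\sigma\|}.
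$$
The following result is a variant of \cite[Thm.~1.1]{gm}. That theorem is
stated for subgroups of $\SL_2(\ZZ)$ and for smooth weights, so we give a
complete proof in \S\ref{s:spectral}.

\begin{prop}\label{p:spectral}
Let $R_1,R_2\geq1$, let $x\geq\max\{100,R_1R_2\}$ and let
$x^{-1}\leq\eta\leq1$. Then, with absolute implied constants,
\begin{align*}
\#\{\gamma\in\cS:\|\gamma\|^2\leq x\}
=~&c_\Gamma\delta(\cS)x(1+O(\eta))\\
&+O\left(\frac{x^{3/4}\log x}{\eta^2(R_1R_2)^{1/4}}
\sqrt{E(\Lambda;R_1)E(\cS;R_2)}\right).
\end{align*}
\end{prop}

We choose $M$ to be a multiple of $2m$ such that $\Gamma$ contains the
principal congruence subgroup of $\cO^1$ of level $M$. We may enlarge $M$
whenever convenient. In particular, we assume that for $p\nmid M$ we have
$\cO\otimes\ZZ_p\simeq\mathrm{M}_2(\ZZ_p)$, that $\ZZ_p^3$ corresponds to the
matrices of trace zero, and that $Q$ is a unit multiple of the determinant.
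Then $\SL_2(\FF_p)$ acts transitively on $Y(\FF_p)$, which has $p^2\pm p$
elements. Since $C$ contains no line, $f$ does not vanish identically on $Y$.
We may therefore assume that
\begin{equation}\label{eq:g}
\#C(\FF_p)\ll p\quad\text{and}\quad g(p)<1,\qquad\text{for $p\nmid M$}.
\end{equation}
If $q$ is square-free and coprime to $\ell M$, strong approximation
\cite[Ch.~28]{voight} shows that $\Gamma(\ell)$ maps onto
$\prod_{p\mid q}\SL_2(\FF_p)$. Hence $\Gamma(\ell)$ is transitive on
$Y(\ZZ/q\ZZ)$.

For $\sigma\in\Gamma$, let
$$
\nu(\sigma;q)=\#\{\bv\in Y(\ZZ/q\ZZ):
f(\bv)\equiv f(\sigma^{-1}\cdot\bv)\equiv0\bmod q\}.
$$
The arithmetic input is the following pair of bounds, which will be proved in
\S\ref{s:spacing}.

\begin{prop}\label{p:spacing}
Assume that $C$ contains no line over $\overline\QQ$. One can choose $M$ so
that, for all $H\geq1$ and all square-free $q$ coprime to $M$,
\begin{equation}\label{eq:sp1}
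\#\{\sigma\in\Gamma:\|\sigma\|\leq H,~\sigma\cdot\y\equiv\y\bmod q\}
\ll H^\ve\left(1+\frac{H^2}{q^2}\right)
\end{equation}
and
\begin{equation}\label{eq:sp2}
\sum_{\substack{\sigma\in\Gamma\\ \|\sigma\|\leq H}}\nu(\sigma;q)
\ll(qH)^\ve(qH+H^2).
\end{equation}
\end{prop}

\begin{proof}[Proof of Theorem \ref{t:level}]
We may assume that $x\geq100$. Put
\begin{align*}
\Lambda&=\{\lambda\in\Gamma(\ell):\lambda\cdot\y\equiv\y\bmod q\},\\
\cS&=\{\gamma\in\Gamma:\gamma^{-1}\in\Xi,~q\mid f(\gamma^{-1}\cdot\y)\}.
\end{align*}
Then $\Lambda$ is a congruence subgroup containing $-1$, and
$\Lambda\cS=\cS$. Since $\|\gamma^{-1}\|=\|\gamma\|$, our task is to count the
$\gamma\in\cS$ with $\|\gamma\|^2\leq x$. By transitivity, the map
\begin{equation}\label{eq:cosets}
\Lambda\backslash\Gamma\to(\Gamma(\ell)\backslash\Gamma)\times Y(\ZZ/q\ZZ),
\qquad \Lambda\gamma\mapsto(\Gamma(\ell)\gamma,\ \gamma^{-1}\cdot\y),
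\end{equation}
is a bijection. Hence $\delta(\cS)=\delta(\Xi)g(q)$, which is $O(q^{-1+\ve})$
by \eqref{eq:g}.

Splitting $\|\sigma\|$ into dyadic intervals and using \eqref{eq:sp1}, we find
that
$$
E(\Lambda;q^2)\ll q^\ve\max_{1\leq H\leq30q^2}
\left(\frac1H+\frac H{q^2}\right)\ll q^\ve.
$$
Next, suppose that $\gamma$ and $\gamma\sigma$ both lie in $\cS$. Then
$\bv=\gamma^{-1}\cdot\y$ is counted by $\nu(\sigma;q)$. The index of
$\Gamma(\ell)$ in $\Gamma$ is at most $\ell^4$, and so \eqref{eq:cosets} and
\eqref{eq:sp2} yield
$$
E(\cS;q)\leq\ell^4\sum_{\|\sigma\|\leq30q}\frac{\nu(\sigma;q)}{\|\sigma\|}
\ll\ell^4q^{1+\ve}.
$$

We now apply Proposition \ref{p:spectral} with $R_1=q^2$ and $R_2=q$, as we may
since $q^3\leq x$. The main term is $c_\Gamma\delta(\Xi)g(q)x$, and the error is
$$
\ll x^\ve\left(\frac{\eta x}{q}+\frac{\ell^2x^{3/4}}{\eta^2q^{1/4}}\right)
\leq\frac{\ell^2x^{1+\ve}}{q}
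\left(\eta+\frac1{\eta^2}\Big(\frac{q^3}{x}\Big)^{1/4}\right).
$$
The theorem follows on taking $\eta=(q^3/x)^{1/12}$.
\end{proof}

\subsection{Proof of the spectral estimate}\label{s:spectral}

Here we prove Proposition \ref{p:spectral}. Let $\varrho$ be the hyperbolic
distance, so that $\|\gamma\|^2=2\cosh\varrho(i,\gamma i)$. Let $B(z,s)$ be the
disc of radius $s$ about $z$, which has area $a_s=2\pi(\cosh s-1)$. Norms and
inner products of functions are taken in $L^2(\Lambda\backslash\HH)$, with
respect to the hyperbolic area.

Let $T_s$ be the operator which integrates a function over $B(z,s)$. It is a
function of the Laplacian, and at the point $\frac14+t^2$ of the spectrum it
acts by the Selberg transform
$$
k_s(t)=2^{3/2}\int_{-s}^s(\cosh s-\cosh u)^{1/2}\cos(tu)\,\mathrm du
$$
(see \cite[\S1.8]{iw}). On the orthogonal complement of the constants, the
spectrum lies in $[\frac3{16},\infty)$. This is due to Selberg \cite{sel} when
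$A$ is split, and follows in general from the Jacquet--Langlands correspondence
\cite{jl}. Thus we need only consider $t\in\RR$, and $t=i\tau$ with
$0<\tau\leq\frac14$. For such $t$, and for $s\geq2$, we have
\begin{equation}\label{eq:k}
k_s(t)\ll s\,e^{s(1/2+|\mathrm{Im}\,t|)}\quad\text{and}\quad
k_s(i\tau)\gg e^{s(1/2+\tau)}.
\end{equation}
The first bound is trivial. For the second, note that the integrand is
non-negative and retain only the range $s-2\leq u\leq s-1$.

Define $s_0$ by $2\cosh s_0=x$, and put $s_j=2+\log R_j$ for $j=1,2$. We claim
that if $|s-s_0|\leq2$, then
\begin{equation}\label{eq:split}
k_s(t)\ll\frac{x^{3/4}\log x}{(R_1R_2)^{1/4}}
\prod_{j=1,2}\left(1+R_j^{-1/2}|k_{s_j}(t)|\right).
\end{equation}
For real $t$ this follows from \eqref{eq:k}, because $x\geq R_1R_2$. For
$t=i\tau$ we use in addition that
$$
x^\tau\leq\Big(\frac{x}{R_1R_2}\Big)^{1/4}R_1^\tau R_2^\tau
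\quad\text{and}\quad R_j^\tau\ll R_j^{-1/2}k_{s_j}(i\tau).
$$

Next we introduce the $\Lambda$-invariant functions
$$
n_{\cS,s}(z)=\#\{\gamma\in\cS:\varrho(z,\gamma i)\leq s\},\qquad
w_\cS=a_\eta^{-1}n_{\cS,\eta},
$$
and we set $I(s)=\frac12\langle T_sw_\cS,w_\Lambda\rangle$. Unfolding
$w_\Lambda$, and remembering that $-1$ acts trivially, we see that $I(s)$ is
the sum over $\gamma\in\cS$ of the proportion of pairs
$(z,z')\in B(i,\eta)\times B(\gamma i,\eta)$ with $\varrho(z,z')\leq s$. The
triangle inequality therefore gives
\begin{equation}\label{eq:sandwich}
I(s_0-2\eta)\leq\#\{\gamma\in\cS:\|\gamma\|^2\leq x\}\leq I(s_0+2\eta).
\end{equation}

Let $s=s_0\pm2\eta$. The integrals of $w_\cS$ and $w_\Lambda$ over
$\Lambda\backslash\HH$ are $2\#(\Lambda\backslash\cS)$ and $2$, respectively.
Hence the constant functions contribute
$$
\frac{2a_s\#(\Lambda\backslash\cS)}{\mathrm{vol}(\Lambda\backslash\HH)}
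=c_\Gamma\delta(\cS)x(1+O(\eta))
$$
to $I(s)$. By \eqref{eq:split}, the spectral theorem and the Cauchy--Schwarz
inequality, the rest of the spectrum contributes
\begin{equation}\label{eq:rest}
\ll\frac{x^{3/4}\log x}{(R_1R_2)^{1/4}}
\left(\|w_\Lambda\|+\frac{\|T_{s_1}w_\Lambda\|}{R_1^{1/2}}\right)
\left(\|w_\cS\|+\frac{\|T_{s_2}w_\cS\|}{R_2^{1/2}}\right).
\end{equation}

It remains to estimate these norms. For any $u>0$, unfolding gives
\begin{equation}\label{eq:unfold}
\|n_{\cS,u}\|^2=2\sum_{\gamma\in\Lambda\backslash\cS}~
\sum_{\substack{\sigma\in\Gamma\\ \gamma\sigma\in\cS}}
\mathrm{area}\big(B(i,u)\cap B(\sigma i,u)\big).
\end{equation}
The two discs are disjoint unless $\|\sigma\|\leq\sqrt2e^u$. Taking $u=\eta$ we
obtain
$$
\|w_\cS\|^2\ll\eta^{-2}E(\cS;R_2).
$$
For larger discs, let $z_0$ be the midpoint of $i$ and $\sigma i$. For every
$z\in\HH$ one has
$$
\cosh\varrho(z,i)+\cosh\varrho(z,\sigma i)
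=2\cosh\big(\tfrac12\varrho(i,\sigma i)\big)\cosh\varrho(z,z_0)
\geq\|\sigma\|\cosh\varrho(z,z_0).
$$
Thus the intersection in \eqref{eq:unfold} lies in a disc about $z_0$ of area
$O(e^u/\|\sigma\|)$. Since $0\leq T_{s_2}w_\cS\leq n_{\cS,s_2+1}$ and
$\sqrt2e^3<30$, it follows that
$$
\|T_{s_2}w_\cS\|^2\ll R_2E(\cS;R_2).
$$
The same bounds hold with $\Lambda,s_1,R_1$ in place of $\cS,s_2,R_2$. Inserting
them into \eqref{eq:rest} and recalling \eqref{eq:sandwich}, we complete the
proof of Proposition \ref{p:spectral}.

\subsection{Proof of the spacing estimates}\label{s:spacing}

We prove Proposition \ref{p:spacing} by fibring the group into conics. The
quaternion $\y$ has square in $-m\det(Q)\QQ^{\times2}$, so that $K=\QQ(\y)$ is
a quadratic field. We have $A=K\oplus K^\perp$, where the sum is orthogonal for
the reduced norm and the elements of $K^\perp$ anticommute with $\y$.

Write $\sigma\in\Gamma$ as $a+b$, with $a\in K$ and $b\in K^\perp$. Then $a$ and
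$b$ lie in the projections of $\cO$, which are fixed lattices. Let
$\bu(\sigma)=(u_1,u_2)\in\ZZ^2$ be the coordinates of $b$ in a basis of the
second lattice. If $\|\sigma\|\leq H$, then $a$ and $\bu(\sigma)$ have size
$O(H)$. Moreover, $\bu(\sigma)$ determines $N_{K/\QQ}(a)=1-\nrd(b)$. A fixed
lattice in $K$ has $O(H^\ve)$ elements of size $O(H)$ with a prescribed norm,
by the divisor bound and Dirichlet's unit theorem. Hence
\begin{equation}\label{eq:fibre}
\#\{\sigma\in\Gamma:\|\sigma\|\leq H,~\bu(\sigma)=\bu\}\ll H^\ve,
\end{equation}
uniformly in $\bu\in\ZZ^2$.

We have $\sigma\y-\y\sigma=2b\y$. After enlarging $M$, it follows that
$\sigma\cdot\y\equiv\y\bmod q$ implies $q\mid\bu(\sigma)$. There are
$O(1+H^2/q^2)$ such vectors of size $O(H)$, and so \eqref{eq:sp1} follows from
\eqref{eq:fibre}.

The second estimate requires a geometric lemma.

\begin{lemma}\label{l:F}
Assume that $C$ contains no line over $\overline\QQ$. After enlarging $M$,
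there is a non-constant $F\in\ZZ[U_1,U_2]$ such that $\nu(\sigma;p)=O(1)$
whenever $\sigma\in\Gamma$ and $p\nmid MF(\bu(\sigma))$.
\end{lemma}

\begin{proof}
Let $G$ be the algebraic group of norm one elements in $A$, which is
isomorphic to $\SL_2$ over $\overline\QQ$. Let $\Sigma\subset G$ be the set of
$\sigma$ for which $C\cap\sigma\cdot C$ has positive dimension. Such a $\sigma$
carries some geometric component of $C$ onto a geometric component of $C$.
Hence $\Sigma$ is a finite union of cosets of the stabilisers of these
components.

We claim that each stabiliser has dimension at most one. Otherwise it would
contain a Borel subgroup, which we may take to be upper triangular. Now $Y$
consists of the matrices of trace zero with a fixed non-zero determinant. Those
with non-zero lower left entry form a single orbit of the Borel subgroup, and
the others form two lines. An invariant irreducible curve must be one of these
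lines, contrary to our hypothesis. This proves the claim.

It follows that $\dim\Sigma\leq1$. Thus the image of $\Sigma$ under the linear
map $\bu$ lies on a plane curve $F=0$, which we may take to be defined over
$\ZZ$. Consider the locus, in the model of $G$ over $\ZZ[1/M]$, on which
$F(\bu(\sigma))\neq0$ and $C\cap\sigma\cdot C$ has positive dimension. It is
constructible, by Chevalley's theorem, and its generic fibre is empty. It
therefore lies above finitely many primes, which we absorb into $M$. If
$p\nmid MF(\bu(\sigma))$, then $C\cap\sigma\cdot C$ is finite over
$\overline\FF_p$, and B\'ezout's theorem gives
$\nu(\sigma;p)\leq2(\deg f)^2$.
\end{proof}

By changing the basis used to define $\bu$, we may assume that the monomial
$U_2^{\deg F}$ occurs in $F$. We may also assume that its coefficient divides
$M$. Let $e$ be square-free and coprime to $M$. For each $u_1$, the congruence
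$F(u_1,u_2)\equiv0\bmod e$ confines $u_2$ to at most $(\deg F)^{\omega(e)}$
residue classes. Hence \eqref{eq:fibre} gives
$$
\#\{\sigma\in\Gamma:\|\sigma\|\leq H,~e\mid F(\bu(\sigma))\}
\ll(eH)^\ve H\left(1+\frac He\right).
$$

The function $\nu(\sigma;q)$ is multiplicative in $q$, and
$\nu(\sigma;p)\ll p$ by \eqref{eq:g}. Lemma \ref{l:F} therefore shows that
$\nu(\sigma;q)\ll q^\ve\gcd(q,F(\bu(\sigma)))$. We conclude that
$$
\sum_{\|\sigma\|\leq H}\nu(\sigma;q)
\ll(qH)^\ve\sum_{e\mid q}eH\left(1+\frac He\right)
\ll(qH)^\ve(qH+H^2).
$$
This is \eqref{eq:sp2}, and the proof of Theorem \ref{t:level} is now complete.

\section{Almost primes and the proof of Theorems \ref{t:almost} and
\ref{t:hyp}}\label{s:weighted}

\subsection{Sieve weights}

We begin by recalling the Rosser--Iwaniec sieve, for which we refer to
\cite[Ch.~11]{opera}.

\begin{lemma}\label{l:sieve}
Let $\kappa\in\{\frac12,1\}$ and let $\cP$ be a set of primes. Let $g$ be a
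multiplicative function such that $0\leq g(p)<1$ and $g(p)\ll1/p$ for
$p\in\cP$, and
$$
\sum_{p\in\cP,~p<z}g(p)\log p=\kappa\log z+O(1).
$$
Let $P(z)$ be the product of the primes $p<z$ in $\cP$, and put
$$
W(z)=\prod_{p\mid P(z)}(1-g(p))\asymp(\log z)^{-\kappa}.
$$
For $s\geq1$ there are real numbers $\lambda^\pm_q$, of modulus at most $1$ and
supported on the divisors $q\leq z^s$ of $P(z)$, such that
$$
\sum_{q\mid n}\lambda^-_q\leq\mathbf 1_{\gcd(n,P(z))=1}
\leq\sum_{q\mid n}\lambda^+_q
$$
for all $n\in\ZZ$. As $z\to\infty$, the sums $W^\pm=\sum_q\lambda^\pm_qg(q)$
satisfy
$$
(\phi_\kappa(s)-o(1))W(z)\leq W^-\leq W(z)\leq W^+
\leq(\Phi_\kappa(s)+o(1))W(z),
$$
locally uniformly in $s$.
\end{lemma}

Here $\phi_\kappa$ and $\Phi_\kappa$ are the usual sieve functions. Both tend
to $1$ as $s\to\infty$, the function $\Phi_\kappa$ is decreasing, and
$\phi_{1/2}(s)>0$ for $s>1$. If $\gamma_E$ is Euler's constant, then
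\begin{equation}\label{eq:linear}
\phi_1(4)=\tfrac12e^{\gamma_E}\log3,\qquad
\Phi_1(s)=\frac{2e^{\gamma_E}}{s}\quad\text{for $s\leq3$}.
\end{equation}
When $\kappa=1$ the upper bound remains valid for $0<s<1$, with this value of
$\Phi_1(s)$, as one sees by sifting only up to $z^s$.

\subsection{Proof of Theorem \ref{t:almost}}

We use the logarithmic weights of Richert \cite{richert}. Choose
$\gamma_0\in\Gamma$ such that $f(\gamma_0\cdot\y)$ is coprime to $M$. Let $\ell$
be a power of $M$ such that $\Gamma(\ell)$ acts trivially on $(\ZZ/M\ZZ)^3$,
and put $\Xi=\Gamma(\ell)\gamma_0$. Then $f(\gamma\cdot\y)$ is coprime to $M$
for all $\gamma\in\Xi$. Let $\cP$ be the set of primes not dividing $M$.

Since $C$ is irreducible over $\QQ$, its geometric components are conjugate.
Let $k$ be the field of definition of one of them. The Lang--Weil estimate
gives $g(p)=n_p/p+O(p^{-3/2})$, where $n_p$ counts the primes of $k$ of degree
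one above $p$. By the prime ideal theorem, Lemma \ref{l:sieve} applies with
$\kappa=1$.

Fix $\Delta>0$, small in terms of $d$, and put
$$
D=x^{1/3-2\Delta},\qquad z=D^{1/4},\qquad \alpha_p=\frac{\log p}{\log D},
\qquad X=c_\Gamma\delta(\Xi)x.
$$
Let $S$ count the $\gamma\in\Xi$ such that $\|\gamma\|^2\leq x$ and
$f(\gamma\cdot\y)$ is coprime to $P(z)$. For $z\leq p<D$, let $S_p$ count those
among them for which $p\mid f(\gamma\cdot\y)$. We shall estimate
$$
S^*=\frac32S-\sum_{z\leq p<D}(1-\alpha_p)S_p.
$$

We apply the lower bound sieve to $S$ with $s=4$. To $S_p$ we apply the upper
bound sieve with $z^s=x^{1/3-\Delta}/p$, in which case $s>4(1-\alpha_p)$ and $s$
lies in a fixed compact subset of $(0,\infty)$. The moduli $q$ and $pq$ that
arise are distinct and at most $x^{1/3-\Delta}$. Hence the error terms from
Theorem \ref{t:level} contribute $O(x^{1-\Delta/4+\ve})$ in total. Since
$\sum_{z\leq p<D}g(p)=\log4+o(1)$, it follows from \eqref{eq:linear} that
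$$
S^*\geq\tfrac12e^{\gamma_E}XW(z)\left(\tfrac32\log3-\log4-o(1)\right)
\gg\frac{x}{\log x}.
$$

Each $\gamma$ is counted in $S^*$ with weight at most $\frac32$, so there are
$\gg x/\log x$ elements of positive weight. For such an element
$n=f(\gamma\cdot\y)$ is non-zero and has no prime factor below $z$. As
$1-\alpha_p\leq0$ for $p\geq D$, we have $\sum_{p\mid n}(1-\alpha_p)<\frac32$.
Since $n\ll x^d$, this gives
$$
\omega(n)<\frac32+\frac{\log|n|}{\log D}
\leq\frac32+\frac{d}{1/3-2\Delta}+o(1)<3d+2,
$$
which proves the first part of the theorem.

Finally, let $f_1$ be an integral polynomial which does not vanish identically
on $Y$. Take a prime $p\asymp x^{1/50}$. The elements $\gamma$ with
$p\mid f_1(\gamma\cdot\y)$ form a union of cosets of $\Gamma(p)$, of density
$O_{f_1}(1/p)$. Theorem \ref{t:level}, with $q=1$ and $\ell=p$, shows that only
$O_{f_1}(x^{49/50})$ of them have $\|\gamma\|^2\leq x$. Hence the points found
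above cannot all lie on $f_1=0$, and this proves Zariski density.

\subsection{Proof of Theorem \ref{t:hyp}}

Take $A=\mathrm M_2(\QQ)$ and $\Gamma=\SL_2(\ZZ)$, and identify
$\bv\in\QQ^3$ with the matrix
$\left(\begin{smallmatrix}-v_2&v_1\\-v_3&v_2\end{smallmatrix}\right)$. Let
$$
Q=X_1X_3-X_2^2,\qquad m=1,\qquad \y=(1,0,1),\qquad f=X_1+X_3.
$$
Then $-m\det(Q)<0$. Moreover $\gamma\y\gamma^{-1}=\gamma\gamma^T\y$, whence
$f(\gamma\cdot\y)=\|\gamma\|^2$. The curve $C$ is the smooth conic
$X_1^2+X_2^2=-1$. We have $c_\Gamma=6$ and, for odd $p$,
$$
g(p)=\frac{p-\chi(p)}{p(p+\chi(p))}.
$$

Write $q=q_0q_1$, where $q_0=\gcd(q,M)$. Let $\Xi$ be the set of $\gamma$ for
which $\|\gamma\|^2$ is odd and divisible by $q_0$. This is a union of cosets
of $\Gamma(2q_0)$. Four of the six elements of $\SL_2(\FF_2)$ give odd values,
and $\SL_2(\FF_p)$ is transitive on $Y(\FF_p)$ for every odd $p$. Hence
$\delta(\Xi)=\frac23g(q_0)$. We apply Theorem \ref{t:level} with the modulus
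$q_1$, obtaining the main term $4g(q)x$. Each odd $n$ arises from
$\frac12r(n-2)r(n+2)$ matrices, and this number vanishes unless
$n\equiv3\bmod4$. The estimate \eqref{eq:hyp} follows.

The matrix $\left(\begin{smallmatrix}1&t\\0&1\end{smallmatrix}\right)$ gives the
value $t^2+2$, which is coprime to $N$ if $t$ is the odd part of $N$. Thus the
proof of Theorem \ref{t:almost} applies with $d=1$. It produces $\gg x/\log x$
matrices for which $\|\gamma\|^2\leq x$ has at most four distinct prime
factors, none of them below $z$. There are $O(x/z)$ integers up to $x$ that are
divisible by the square of a prime $p\geq z$, and each arises from $O(x^\ve)$
matrices. On discarding these we complete the proof.

\section{Sums of two squares and the proof of Theorem
\ref{t:triple}}\label{s:triple}

Throughout this section the implied constants may depend on $h_1,h_2,h_3$ and
$\Delta$, and we may assume that $\Delta<\frac1{12}$. The parity argument below
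is the one used by Iwaniec \cite{iw72} with the half-dimensional sieve. The use
of a second sieve to remove the multiplicity of representations follows Hooley
\cite{h3}.

\subsection{The quadric}

Let $Y$ be the surface
$$
X_3^2-X_1^2-X_2^2=(h_1-h_2)^2,
$$
for which $-m\det(Q)<0$, and let $f=X_3+2h_3-h_1-h_2$. If $\bv\in Y$ and we
write $v_3=2n+h_1+h_2$, then
\begin{equation}\label{eq:n}
v_1^2+v_2^2=4(n+h_1)(n+h_2)\quad\text{and}\quad f(\bv)=2(n+h_3).
\end{equation}
The curve $C$ is the smooth conic $X_1^2+X_2^2=4(h_1-h_3)(h_2-h_3)$.

By Hooley's theorem \cite{h2} there is an integer $n_0$ with $n_0+h_j\in\cB$
for $j=1,2,3$. We choose $\y\in Y(\ZZ)$ with $y_3=2n_0+h_1+h_2$, and we fix any
admissible group $\Gamma$. We may assume that $2(h_1-h_2)(h_1-h_3)(h_2-h_3)$
divides $M$. Let $a_j$ be the largest divisor of $n_0+h_j$ composed of primes
dividing $M$. Then $a_j\in\cB$, and $(n_0+h_j)/a_j$ is an odd element of $\cB$,
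so that it is congruent to $1$ modulo $4$.

Let $\ell_0$ be a power of $M$ such that $\Gamma(\ell_0)$ acts trivially on
$\ZZ^3$ modulo $8Ma_1a_2a_3$. For $\gamma\in\Gamma(\ell_0)$, put
$\bv=\gamma\cdot\y$ and define $n=n(\gamma)$ as above. Then $n$ is an integer
congruent to $n_0$ modulo $4Ma_1a_2a_3$. Hence, for $j=1,2,3$,
\begin{equation}\label{eq:ab}
n+h_j=a_jb_j,\qquad\gcd(b_j,M)=1,\qquad b_j\equiv1\bmod4.
\end{equation}

The group $\SL_2(\RR)$ is connected, and so it preserves the sheet
$v_3\geq|h_1-h_2|$ of $Y(\RR)$. Thus $b_1$ and $b_2$ are positive. They are also
coprime, since $h_1-h_2$ divides $M$. It now follows from \eqref{eq:n} that
every prime $p\equiv3\bmod4$ divides each of them to an even power. We have
therefore shown that
\begin{equation}\label{eq:two}
n(\gamma)+h_1\in\cB\quad\text{and}\quad n(\gamma)+h_2\in\cB,
\qquad\text{for all $\gamma\in\Gamma(\ell_0)$}.
\end{equation}

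\subsection{Two sieves}

Let $\cP_1$ and $\cP_2$ be the sets of primes $p\nmid M$ with $p\equiv1\bmod4$
and $p\equiv3\bmod4$, respectively. For each $p\in\cP_1$ we fix a square root
$\iota_p$ of $-1$ modulo $p$. Exactly $2p$ of the $p(p+1)$ points of $Y(\FF_p)$
satisfy $v_1+\iota_pv_2=0$. For $p\in\cP_2$, exactly $p+1$ of the $p(p-1)$
points satisfy $f(\bv)=0$. The corresponding densities are
$$
g_1(p)=\frac2{p+1}\quad\text{and}\quad g_2(p)=g(p)=\frac{p+1}{p(p-1)}.
$$
They satisfy the hypotheses of Lemma \ref{l:sieve}, with $\kappa=1$ and
$\kappa=\frac12$, respectively.

Let $s_1$ be a large constant, and put
$$
D_1=x^{\Delta/100},\qquad z_1=D_1^{1/s_1},\qquad
D_2=x^{1/3-\Delta/2},\qquad z_2=x^{1/3-\Delta}.
$$
Then $D_2=z_2^{s_2}$ for a constant $s_2>1$. We define two functions on
$\Gamma(\ell_0)$, with values in $\{0,1\}$. Let $\theta_1(\gamma)=1$ if and only
if $p\nmid v_1+\iota_pv_2$ for all $p<z_1$ in $\cP_1$. Let $\theta_2(\gamma)=1$
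if and only if $p\nmid f(\bv)$ for all $p<z_2$ in $\cP_2$.

\begin{lemma}\label{l:vector}
If $s_1$ is sufficiently large, then
$$
\sum_{\substack{\gamma\in\Gamma(\ell_0)\\ \|\gamma\|^2\leq x}}
\theta_1(\gamma)\theta_2(\gamma)\gg\frac{x}{(\log x)^{3/2}}.
$$
\end{lemma}

\begin{proof}
For $j=1,2$, Lemma \ref{l:sieve} provides bounds
$\theta_j^-\leq\theta_j\leq\theta_j^+$ which involve only moduli up to $D_j$.
We denote the associated quantities by $W_j$ and $W_j^\pm$. As in the vector
sieve of Br\"udern and Fouvry \cite{bf}, we have
$$
\theta_1\theta_2=\theta_1^+\theta_2-(\theta_1^+-\theta_1)\theta_2
\geq\theta_1^+\theta_2^--(\theta_1^+-\theta_1^-)\theta_2^+.
$$

On expanding the right hand side, we meet square-free moduli $e\leq D_1$ and
$q\leq D_2$, composed of primes in $\cP_1$ and $\cP_2$, respectively. The
elements of $\Gamma(\ell_0)$ with $p\mid v_1+\iota_pv_2$ for all $p\mid e$ form
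a union of cosets of $\Gamma(\ell_0e)$. By transitivity, this union has density
$\delta(\Gamma(\ell_0))g_1(e)$. We may therefore apply Theorem \ref{t:level}
with $\ell=\ell_0e$. The total error is
$$
\ll\sum_{e\leq D_1}\sum_{q\leq D_2}e^2q^{-3/4}x^{11/12+\ve}
\ll x^{1+3\Delta/100-\Delta/8+\ve},
$$
which is negligible. The main term is $c_\Gamma\delta(\Gamma(\ell_0))x$
multiplied by
\begin{align*}
W_1^+W_2^-&-(W_1^+-W_1^-)W_2^+\\
&\geq W_1W_2\Big(\phi_{1/2}(s_2)
-\big(\Phi_1(s_1)-\phi_1(s_1)\big)\Phi_{1/2}(s_2)-o(1)\Big).
\end{align*}
Here $\phi_{1/2}(s_2)>0$, while $\Phi_1(s_1)-\phi_1(s_1)\to0$ as
$s_1\to\infty$. Since $W_1W_2\asymp(\log x)^{-3/2}$, the lemma follows.
\end{proof}

\subsection{Conclusion of the proof}

We fix $s_1$ as in Lemma \ref{l:vector}, and consider the elements $\gamma$
counted there. Each has $n(\gamma)\ll x$. We claim that a given integer $n$
arises from only $O(1)$ of them.

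The integer $n$ determines $v_3$. By \eqref{eq:n}, it also determines the norm
$N\ll x^2$ of the non-zero Gaussian integer $\xi=v_1+iv_2$. We consider the
factorisation of the ideal $(\xi)$ above each prime $p\mid N$. If $p$ does not
split in $\ZZ[i]$, then it is determined by $N$. The same holds if $p\in\cP_1$
and $p<z_1$, because $\theta_1(\gamma)=1$ means that one specified prime above
$p$ does not divide $\xi$. The remaining primes either divide $M$ or are at
least $z_1$. Counted with multiplicity, $N$ has $O(1)$ prime factors of the
first kind by \eqref{eq:ab}, and $O(1)$ of the second kind because $z_1$ is a
fixed power of $x$. Hence there are $O(1)$ choices for $\xi$, and so for $\bv$.
The stabiliser of $\y$ in $\SL_2(\RR)$ is compact, so that its stabiliser in
$\Gamma$ is finite. This proves the claim.

We thus obtain $\gg x/(\log x)^{3/2}$ distinct integers $n\ll x$, all of which
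satisfy \eqref{eq:two}. They are bounded below, so after discarding $O(1)$ of
them we may assume that $n$ and $n+h_3$ are positive. By \eqref{eq:ab}, the
number of primes $p\equiv3\bmod4$ dividing $b_3$, counted with multiplicity, is
even. Each of these primes is at least $z_2=x^{1/3-\Delta}$, since
$\theta_2(\gamma)=1$. As $4(\frac13-\Delta)>1$, there are fewer than four of
them when $x$ is large. If there are none, then $n+h_3\in\cB$. Otherwise
$n+h_3=p_1p_2b$, with $b\in\cB$ and $p_1,p_2\geq x^{1/3-\Delta}$.

Theorem \ref{t:triple} follows on replacing $\Delta$ by $\Delta/2$ and $x$ by a
sufficiently small constant multiple of $x$.

\begin{thebibliography}{99}

\bibitem{bgs}
J. Bourgain, A. Gamburd and P. Sarnak, Affine linear sieve, expanders, and
sum-product. {\em Invent.\ Math.} {\bf 179} (2010), 559--644.

\bibitem{bf}
J. Br\"udern and \'E. Fouvry, Lagrange's four squares theorem with almost prime
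variables. {\em J.\ reine angew.\ Math.} {\bf 454} (1994), 59--96.

\bibitem{fr}
T. Freiberg, On the $k$-tuples conjecture for sums of two squares.
Preprint, arXiv:2612.49952.

\bibitem{fkr}
T. Freiberg, P. Kurlberg and L. Rosenzweig, Poisson distribution for gaps
between sums of two squares and level spacings for toral point scatterers.
{\em Commun.\ Number Theory Phys.} {\bf 11} (2017), 837--877.

\bibitem{fi}
J.B. Friedlander and H. Iwaniec, Hyperbolic prime number theorem.
{\em Acta Math.} {\bf 202} (2009), 1--19.

\bibitem{opera}
J.B. Friedlander and H. Iwaniec, {\em Opera de cribro}. Colloq.\ Publ.\
{\bf 57}, Amer.\ Math.\ Soc., 2010.

\bibitem{gm}
L. Grimmelt and J. Merikoski, Weighted averages of $\SL_2(\RR)$ automorphic
kernel. Part I: non-oscillatory functions. Preprint, arXiv:2505.00489.

\bibitem{hk}
J. Hong and A. Kontorovich, Almost prime coordinates for anisotropic and thin
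Pythagorean orbits. {\em Israel J.\ Math.} {\bf 209} (2015), 397--420.

\bibitem{h2}
C. Hooley, On the intervals between numbers that are sums of two squares. II.
{\em J.\ Number Theory} {\bf 5} (1973), 215--217.

\bibitem{h3}
C. Hooley, On the intervals between numbers that are sums of two squares. III.
{\em J.\ reine angew.\ Math.} {\bf 267} (1974), 207--218.

\bibitem{ind}
K.-H. Indlekofer, Scharfe untere Absch\"atzung f\"ur die Anzahlfunktion der
$B$-Zwillinge. {\em Acta Arith.} {\bf 26} (1974), 207--212.

\bibitem{iw72}
H. Iwaniec, Primes of the type $\varphi(x,y)+A$ where $\varphi$ is a quadratic
form. {\em Acta Arith.} {\bf 21} (1972), 203--234.

\bibitem{iw}
H. Iwaniec, {\em Spectral methods of automorphic forms}. 2nd ed., Grad.\ Stud.\
Math.\ {\bf 53}, Amer.\ Math.\ Soc., 2002.

\bibitem{jl}
H. Jacquet and R.P. Langlands, {\em Automorphic forms on $\mathrm{GL}(2)$}.
Lecture Notes in Math.\ {\bf 114}, Springer, 1970.

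\bibitem{ls}
J. Liu and P. Sarnak, Integral points on quadrics in three variables whose
coordinates have few prime factors. {\em Israel J.\ Math.} {\bf 178} (2010),
393--426.

\bibitem{ns}
A. Nevo and P. Sarnak, Prime and almost prime integral points on principal
homogeneous spaces. {\em Acta Math.} {\bf 205} (2010), 361--402.

\bibitem{nowak}
W.G. Nowak, On the distribution of $M$-tuples of $B$-numbers.
{\em Publ.\ Inst.\ Math.\ (Beograd)} {\bf 77} (2005), 71--78.

\bibitem{richert}
H.-E. Richert, Selberg's sieve with weights. {\em Mathematika} {\bf 16} (1969),
1--22.

\bibitem{sxue}
P. Sarnak and X. Xue, Bounds for multiplicities of automorphic representations.
{\em Duke Math.\ J.} {\bf 64} (1991), 207--227.

\bibitem{sed}
A. Sedunova, On the hyperbolic prime number theorem.
Preprint, arXiv:2609.28200.

\bibitem{sel}
A. Selberg, On the estimation of Fourier coefficients of modular forms.
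{\em Proc.\ Sympos.\ Pure Math.} {\bf 8}, 1--15, Amer.\ Math.\ Soc., 1965.

\bibitem{sx}
I.E. Shparlinski and Y. Xiao, Arithmetic structure of $L_2$-norms of
$\SL_2(\ZZ)$ matrices. Preprint, arXiv:2609.21460.

\bibitem{voight}
J. Voight, {\em Quaternion algebras}. Grad.\ Texts in Math.\ {\bf 288},
Springer, 2021.

\end{thebibliography}

\end{document}
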